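# Almost nonobtuse conforming meshes of polynomial size in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ simplices in $\mathbb R^d$ have a conforming triangulation with at most $(n/\gamma)^{c(d)}$ simplices, all of whose dihedral angles are at most $\pi/2+\gamma$. The bound is independent of the lengths, angles and distances in the input, and it applies to every polyhedral domain. The angle $\pi/2$ cannot be lowered. The proof rests on the factorization of an element map into a diagonal matrix and a matrix with unit columns. We make the second factor almost orthogonal and place no restriction on the first.

## 1 Introduction

A finite element mesh should fit the boundary and interfaces of a domain, have well-shaped elements, and be small. These demands compete. Meshes of bounded aspect ratio, such as those in [16], need arbitrarily many elements in a thin domain, even if it has few faces. Upper bounds on angles allow anisotropic elements and still yield interpolation error estimates [2, 13]. One therefore seeks the best angle bound attainable with a number of elements polynomial in the number of faces; see [4, 7] for background.

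In [15, 18], conforming triangulations of polynomial size were constructed for planar straight line graphs, with angles at most $7\pi/8$ and $11\pi/15$, respectively. In [5], Bishop obtained angles at most $\pi/2+\gamma$ with $O(n^2/\gamma^2)$ triangles, and nonobtuse triangulations with $O(n^{2.5})$ triangles. In [3], point sets in $\mathbb R^d$ were triangulated with $O(n^{\lceil d/2\rceil})$ nonobtuse simplices, but no edges or faces are prescribed there.

This leaves the question of whether polyhedra have almost nonobtuse meshes of polynomial size. To our knowledge, it has been open even for $d=3$. We answer it affirmatively in every dimension.

Our starting point is an idea of Ishizaka, Kobayashi and Tsuchiya [12]. They write an element map as $\widetilde A\widehat A$, where $\widehat A$ is diagonal and $\widetilde A$ has unit columns, and measure $\widetilde A$ by a parameter $H_T$. We use this idea twice. First, $H_T$ controls the error made in straightening a curved simplex, however thin it is. Second, the angle bound depends only on $\widetilde A$. As a result, the two ends of a tall prism can be refined independently, which stops refinement from propagating through the mesh.

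The main difficulty is to cut the domain into polynomially many layers of such prisms when the input has arbitrarily separated scales. We use hypersurfaces almost orthogonal to all faces, and we cross each long range of scales with a single layer.

Several tools are borrowed. The background mesh is a linear cylindrical decomposition [8], and straightening goes back to [19]. Our tangent fields are modelled on Lipschitz stratifications [17], and the truncation in Lemma 7 on the width functions in [1]. Lemma 10 is in the spirit of parametric search [14], and Lemma 11 resembles the mixed complex in [10].

Section 2 fixes notation. Section 3 treats the parameter $H_T$ and sets up an induction. Section 4 constructs functions with almost tangential gradients. Section 5 decomposes the domain. Section 6 proves the main result, Theorem 1.

## 2 Preliminaries

### 2.1 Ordered Meshes

Complexes are finite and have convex polytopes as cells. A *mesh* is a simplicial complex with a linear order on its vertices. We write its simplices as $T=[x_0,\dots,x_k]$ in increasing order and call $x_i-x_{i-1}$ the *path edges*.

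The *edgewise subdivision* of order $q$ splits each $k$-simplex into $q^k$ simplices [11]. Their path edges are those of the parent, permuted and divided by $q$. The new vertices are ordered by the piecewise linear extension of the rank.

The product of two meshes is triangulated by the chains of the product order [9] and is ordered lexicographically. The path edges of a maximal simplex in $S\times S'$ are those of $S$ and $S'$. In particular, a prism with bottom $[a_0,\dots,a_k]$ and top $[b_0,\dots,b_k]$ is divided into
$$[a_0,\dots,a_i,b_i,\dots,b_k],\qquad 0\le i\le k. \tag{2.1}$$

**Lemma 1.** *Let $\kappa$ be a convex $k$-polytope.*

(i) *A $C^1$ map of $\kappa$ that sends each face into itself, with positive Jacobian on each face, is a homeomorphism.*

(ii) *Suppose that a sum of positively oriented $k$-simplices in $\kappa$ has its simplicial boundary in $\partial\kappa$. Then almost all points of $\kappa$ are covered equally often. If they are covered once, the simplices triangulate $\kappa$.*

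**Proof.** (i) On each face, the linear homotopy to the identity shows that the degree is one. The map is open on the relative interior, so it preserves the interior, and each interior point has one preimage.

(ii) The covering number does not change across a facet. If it is one, each facet not in $\partial\kappa$ is shared with a simplex on its other side. This property, together with a generic point covered once, characterizes triangulations [9, Section 4.5]. ∎

### 2.2 Polynomial Bounds and Tame Maps

The letter $c$ and the constants in $O(\cdot)$ depend only on $d$. The *input* consists of at most $M$ simplices in $\mathbb R^d$, where the integer $M$ exceeds a constant depending on $d$. We set $\varepsilon:=1/M$.

A quantity is *moderate* if its absolute value is at most $M^c$. The letter $P$ denotes a moderate number that may change from line to line. A *small* parameter is the reciprocal of a moderate integer, chosen sufficiently small relative to the quantities introduced before it. Only $O(1)$ such choices are made in succession.

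A real number is *constructible* if it is the unique solution of a first-order formula of length $O(1)$ over the ordered field $\mathbb R$, whose parameters are input coordinates or moderate integers. The parameters may be selected by any procedure. We use three facts.

- **(C1)** There are only moderately many such formulas.
- **(C2)** A number defined uniquely from constructible numbers by a formula of length $O(1)$ is constructible.
- **(C3)** A subset of $\mathbb R$ defined by such a formula consists of $O(1)$ points and intervals with constructible endpoints.

The first two are immediate, and the third follows from the Tarski–Seidenberg theorem [6].

Cut-off functions and partitions of unity are built from fixed $C^{20}$ splines with rational coefficients. A continuous map on part of a complex is *tame* if, on each cell,

- the map and its derivatives are moderate, and
- near each point, its graph is defined by a formula as above.

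Derivatives are meant up to order 20, less the number of differentiations used to define the map, which is always below ten. Tameness on a set includes tameness on a $1/P$-neighbourhood of that set in the complex. Tameness *at scale $r$* about $p$ refers to the coordinates $(x-p)/r$.

Tame maps preserve constructible points. They are closed under sums, products, cellwise composition, and solution of implicit equations with moderate inverse Jacobian. A *tame immersion* also satisfies $|D\Psi\,\xi|\ge|\xi|/P$ on each cell.

## 3 Parameter $H_T$ and Curved Meshes

### 3.1 Factorization of the Element Map

For $T=[x_0,\dots,x_k]$, let $\alpha_i:=|x_i-x_{i-1}|$. Following [12], we factor the matrix of path edges as $\widetilde A\widehat A$ with $\widehat A:=\operatorname{diag}(\alpha_1,\dots,\alpha_k)$, and set
$$h_T:=\operatorname{diam}T,\qquad H_T:=\frac{\prod_i\alpha_i}{|T|}\,h_T=\frac{k!\,h_T}{\det(\widetilde A^{\top}\widetilde A)^{1/2}}.$$
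In [12] the edges are selected by a standard position. Here they are selected by the order.

**Definition 1.** A simplex is *semiregular* if $H_T/h_T$ is moderate. It is *almost orthogonal* if $\widetilde A^\top\widetilde A=\mathrm{Id}+O(\varepsilon)$.

The path edges of a face are images of orthogonal vectors under $\widetilde A$. Hence faces inherit both properties.

**Lemma 2.** *Linear interpolation $I_T$ satisfies*
$$|\nabla I_Tf|\le c\,\frac{H_T}{h_T}\operatorname{Lip}f,\qquad |\nabla(f-I_Tf)|\le cH_T\sup_T|D^2f|, \tag{3.1}$$
*where the Lipschitz constant is taken over the vertices. The dihedral angles of an almost orthogonal simplex are at most $\pi/2+O(\varepsilon)$.*

**Proof.** For $\xi$ parallel to $T$, we have $|\xi|\le c(H_T/h_T)|\widetilde A^\top\xi|$. The entries of $\widetilde A^\top\nabla I_Tf$ are difference quotients of $f$. Each entry of $\widetilde A^\top\nabla(f-I_Tf)$ vanishes somewhere on the corresponding edge. This gives (3.1).

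The simplex with path edges $\alpha_ie_i$ has barycentric gradients $e_i/\alpha_i-e_{i+1}/\alpha_{i+1}$, with undefined terms omitted. Their mutual inner products are nonpositive, so this simplex is nonobtuse. The map $\widetilde A$ is within $O(\varepsilon)$ of an isometry and changes angles between hyperplanes by $O(\varepsilon)$. ∎

### 3.2 Background Mesh

**Lemma 3.** *Moderately many constructible simplices in $\mathbb R^d$ are subcomplexes of a semiregular mesh of a box. The mesh has moderate size and constructible vertices.*

**Proof.** Each simplex is an intersection of $O(1)$ half-spaces. It thus suffices to mesh a box containing a given ball so that none of $n$ given hyperplanes cuts a simplex. We use induction on the dimension, starting from a point.

For a unit normal $\nu$, at most $(n+1)^{d-1}$ vectors $e\in\{1,\dots,n+1\}^d$ satisfy $|e\cdot\nu|<1/(2\sqrt d)$. Hence there is an $e$ for which all the hyperplanes are graphs of moderate slope over $e^\perp$. Add two constant graphs enclosing the ball. In $e^\perp$, apply the induction hypothesis to the hyperplanes on which two graphs coincide.

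Over each resulting simplex, the graphs are totally ordered. Between the two added graphs, divide the region bounded by consecutive graphs according to (2.1), omitting the simplices with $a_i=b_i$. This rule commutes with restriction to faces and so defines a mesh, ordered lexicographically. Each new simplex has one vertical path edge, and the others are lifts of the old path edges with moderate slope. Thus $H_T/h_T$ grows by a moderate factor. ∎

### 3.3 Curved Meshes

Let $\Psi$ be a tame immersion of a complex. For a simplex $S$ in a cell, write $S^\Psi:=(I_S\Psi)(S)$. By (3.1), a semiregular subdivision of small mesh size satisfies
$$|(D\Psi(y)-DI_S\Psi)\xi|\le\varepsilon|D\Psi(y)\xi|\qquad(y\in S,\ \xi\parallel S). \tag{3.2}$$

**Lemma 4.** *Suppose also that $\Psi$ is a homeomorphism onto a complex $K$ and that the preimage of each cell is a subcomplex. Then, for such a subdivision, the simplices $S^\Psi$ form a semiregular subdivision of $K$.*

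**Proof.** By (3.2), the simplices are semiregular and have the orientation given by $\Psi$. The linear homotopy from $\Psi$ to its interpolant keeps the preimage of each cell in that cell. The covering number is therefore one, and Lemma 1(ii) applies. ∎

**Definition 2.** A *$\Psi$-mesh* is a subdivision into a mesh of moderate size, with constructible vertices, such that (3.2) holds and every $S^\Psi$ is almost orthogonal.

A $\Psi$-mesh is semiregular, with a bound depending only on the upper and lower bounds for $D\Psi$. We prove the following statement by induction on $m\le d$.

> **$(A_m)$** Any input consisting of simplices of dimension at most $m$ consists of subcomplexes of an almost orthogonal mesh of moderate size with constructible vertices.

The case $m=0$ is trivial. From now on, we assume $(A_{m-1})$.

**Lemma 5.** *Let $K\subset\mathbb R^d$ be a complex of dimension at most $m-1$, of moderate size and diameter, with constructible vertices. Let $\Psi:K\to\mathbb R^d$ be a tame immersion. There is a $\Psi$-mesh of any prescribed small mesh size that refines any two given subdivisions of moderate size with constructible vertices.*

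**Proof.** Lemma 3 and edgewise subdivision give a semiregular common refinement satisfying (3.2). Apply $(A_{m-1})$, with a power of $M$ in place of $M$, to all its simplices $S^\Psi$. Pull the result back by the maps $I_S\Psi$. These maps agree on common faces, so we obtain a semiregular mesh of $K$. Another edgewise subdivision gives the prescribed size and (3.2). The two instances of (3.2) show that the new simplices $S^\Psi$ are almost orthogonal. ∎

## 4 Functions with Almost Tangential Gradients

Let $\mathbb T$ be the mesh that Lemma 3 provides for the input. Denote its box by $Q$, its vertex set by $V$, its hat functions by $\lambda_a$, and its interpolation operator by $I$. Since $Q$ is convex, (3.1) gives
$$\operatorname{Lip}(If)\le P\operatorname{Lip}(f|_V). \tag{4.1}$$

In this section, the origin is a vertex, the unit of length is any constructible number, and $B$ is a ball of moderate radius about the origin. All sets are intersected with $Q$.

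A *tangent field* is a tame vector field $u$ such that $u(x)$ is parallel to every simplex of $\mathbb T$ containing $x$. For tame $f$, the derivative $\partial_uf$ does not depend on the simplex in which it is computed. It is therefore tame, and in particular Lipschitz across simplices. We write $\nabla_\sigma$ for the gradient within a simplex $\sigma$.

**Lemma 6.** (i) *A tangent field satisfies $|\partial_u\lambda_a|\le P\lambda_a$. Hence, for small $|\tau|$, the points $x$ and $x+\tau u(x)$ lie in the same open simplex.*

(ii) *Let $z\in\sigma\cap B$ have distance at least $\rho\ge1/P$ from $\partial\sigma$, and let $\xi\parallel\sigma$ be moderate. If $z$ and $\xi$ are constructible, there is a tangent field $u$ on $2B$ with $u(z)=\xi$.*

**Proof.** (i) Let $\sigma$ contain $x$ and $a$, and let $b$ be its nearest other vertex to $a$. Then $|\nabla_\sigma\lambda_a|\le P/|a-b|$. The point $x':=x+\lambda_a(x)(b-a)$ lies on the facet opposite $a$. If $|x-x'|$ is small, then $u(x')\cdot\nabla_\sigma\lambda_a=0$ and $|u(x)-u(x')|\le P|x-x'|$. Otherwise, $|u(x)|\le P|x-x'|$. In both cases,
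$$|\partial_u\lambda_a(x)|\le P|x-x'|/|a-b|=P\lambda_a(x).$$

(ii) Applying (4.1) to $|x|$ gives $\lambda_a(z)|a-z|\le P$ for each vertex $a$ of $\sigma$. The number $r_a:=\rho/\lambda_a(z)$ is at most the altitude of $\sigma$ from $a$. Thus $\chi_a(x):=(1-|x-a|/r_a)_+$ vanishes at the other vertices of $\sigma$. Both $\chi_a$ and $\chi_a(x)(x-z)$ have moderate Lipschitz constants. Set
$$g:=\sum_{a\in V\cap\sigma}\frac{\partial_\xi\lambda_a}{\lambda_a(z)}\chi_a,\qquad u(x):=\sum_{b\in V}\lambda_b(x)g(b)(b-x).$$
The coefficients in $g$ are at most $|\xi|/\rho$ in absolute value. The field $u$ is parallel to the simplices, and $u(z)=\xi$. Finally, $u=I\big(g\cdot(\mathrm{id}-z)\big)-(x-z)Ig$ is tame by (4.1). ∎

**Lemma 7.** *Let $f$ be tame on $2B$, let $u_1,u_2$ be tangent fields there, and let $\delta$ be small. There are a tame function $F$ and a tangent field $w$ on $B$ such that, in every simplex $\sigma$,*
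$$|F-f|\le\delta,\quad|\partial_{u_i}(F-f)|\le\delta,\quad|\nabla_\sigma F|\le\operatorname{Lip}f+\delta,\quad|\nabla_\sigma F-w|\le\delta.$$

**Proof.** Start from $(F,w)=(f,0)$ and perform rounds $k=0,\dots,d$ on slightly shrinking balls. After round $k$, the inequalities will hold with $(k+1)\delta/(d+1)$ in place of $\delta$. The last one is required only within a small distance $\rho_k$ of the $k$-skeleton. Set $\rho_{-1}:=1$.

In round $k$, take a spline partition of unity $\{\chi_j\}$ on a grid of small spacing $h$. The constants $P$ below do not depend on $h$. Call $j$ *active* if some $k$-simplex $\sigma_j$ contains a point $z_j$ within distance $h$ of $\operatorname{supp}\chi_j$ and at distance at least $\rho_{k-1}/2$ from $\partial\sigma_j$. Choose such a simplex and its lexicographically first such point. Set
$$\xi_j:=\nabla_{\sigma_j}F(z_j),\qquad g_j(x):=F(z_j)+\xi_j\cdot(x-z_j)-F(x).$$
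For any tangent field $u$, the function $\partial_ug_j$ vanishes at $z_j$. Hence
$$|\partial_ug_j|\le Ph\quad\text{on }B(z_j,ch). \tag{4.2}$$

By Lemma 6, extend an orthonormal basis of $\sigma_j$ at $z_j$ to tangent fields. These fields are nearly orthonormal on $B(z_j,ch)$, so they span every $k$-simplex there. By (4.2), $g_j$ varies by at most $Ph^2$ on the part of each such simplex in this ball. Consequently, $g_j$ maps the points of $\operatorname{supp}\chi_j$ within distance $h^2$ of the $k$-skeleton into moderately many intervals of length $Ph^2$.

Take a spline partition of unity on $\mathbb R$ with spacing $h^2$. Let $\theta_j'$ be the sum of those members whose supports meet these intervals, and let $\theta_j(0)=0$. Then $0\le\theta_j'\le1$, $\theta_j'=1$ on the intervals, and $|\theta_j|\le Ph^2$. Locally, $\theta_j$ is specified by $O(1)$ moderate integers, so it is tame.

Extend $\xi_j$ to a tangent field $w_j$. With sums over active $j$, put $\beta_j:=\chi_j\theta_j'(g_j)$, $\beta:=\sum\beta_j\in[0,1]$, and
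$$F^{\rm new}:=F+\sum\chi_j\theta_j(g_j),\qquad w^{\rm new}:=(1-\beta)w+\sum\beta_jw_j.$$
Since $|\nabla\chi_j|\le c/h$ and $|w_j-\xi_j|\le Ph$ on $\operatorname{supp}\chi_j$, we have
$$\nabla_\sigma F^{\rm new}=(1-\beta)\nabla_\sigma F+\sum\beta_jw_j+O(Ph).$$
This formula and (4.2) preserve the first three inequalities up to $O(Ph)$. Moreover,
$$\nabla_\sigma F^{\rm new}-w^{\rm new}=(1-\beta)(\nabla_\sigma F-w)+O(Ph).$$
A point within $\rho_k:=h^2$ of the $k$-skeleton either lies within $\rho_{k-1}$ of the $(k-1)$-skeleton or has $\beta=1$. This completes the round. The $d$-skeleton is $Q$, so the lemma follows. ∎

## 5 Decomposition into Layers and Junctions

### 5.1 Clusters

Let $N:=\#V$. Start from the one-point subsets of $V$, and repeatedly merge two sets at minimal distance. We call all sets that occur *clusters* and denote the parent of $C\ne V$ by $C'$.

Set $s_C:=0$ for a one-point cluster. For a cluster with children $C_\pm$, set $s_C:=\#C\cdot\operatorname{dist}(C_+,C_-)$. Let $s(a,b)$ be the value $s_C$ of the smallest cluster containing $a$ and $b$. The merging distances do not decrease, so $s$ is an ultrametric and
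$$s(a,b)/N\le|a-b|\le s(a,b),\qquad s_{C'}\ge(1+1/N)s_C. \tag{5.1}$$

Fix $p\in C$ as the origin. Let $\lambda_C:=\sum_{a\in C}\lambda_a$ and $\phi_C:=\sum_{a\notin C}s(a,p)\lambda_a$. From (4.1) and (5.1), we obtain
$$\operatorname{Lip}\phi_C\le P,\qquad|x|-s_C\le\phi_C(x)\le P|x|,\qquad1-\lambda_C\le\phi_C/s_{C'}. \tag{5.2}$$
For $C=V$, we simply have $\lambda_C=1$ and $\phi_C=0$.

A *ray* of $C$ is a segment in a simplex of $\mathbb T$ running from $\{\lambda_C=1\}$ to $\{\lambda_C=0\}$. A point $x$ with $0<\lambda_C(x)<1$ lies on exactly one ray. Its initial point and direction are
$$x_C:=\lambda_C(x)^{-1}\sum_{a\in C}\lambda_a(x)\,a,\qquad v_C:=x-x_C.$$
By (4.1), the maps $\lambda_C$, $\phi_C$ and $\lambda_Cx_C$ are tame on balls of moderate radius, at any scale $r\in[s_C,s_{C'}]$. Thus $v_C$ is a tangent field where $\lambda_C\ge1/4$, and $\partial_{v_C}\phi_C=\phi_C$.

The set $K_r:=\{\phi_C=r/2\}$ is a complex with cells $K_r\cap\sigma$, and it meets each ray once. The projection $\pi(x):=x_C+r\,v_C/(2\phi_C)$ and the function $\phi_C$ are tame coordinates, with tame inverse, where $\lambda_C\ge1/4$ and $1/P\le\phi_C/r\le P$.

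### 5.2 Walls

Let $C$ have children $C_\pm$, and take $s_C$ as the unit of length. Then $\phi_{C_\pm}=\phi_C+\lambda_{C_\mp}$. Define
$$f_1:=\tfrac18-\phi_C,\qquad f_2:=\lambda_{C_+}-\lambda_{C_-},\qquad Y:=\{f_1=f_2=0\},$$
$$U_1(t):=\{|f_1|\le t\},\qquad U_2(t):=\{f_1\ge-t,\ |f_2|\le t\}.$$
The wall $U_1(0)$ encloses $C$ and is empty for $C=V$. The wall $U_2(0)$ separates the children. Let $\chi_{i,t}$ be a cut-off function of $(f_1,f_2)$ that equals one on $U_i(t/2)$ and vanishes outside $U_i(t)$.

Set $\rho:=1/(100N)$ and
$$U_C:=U_1(\rho)\cup U_2(\rho),\qquad\Omega_C:=\{\phi_C\le(\tfrac18+\rho)s_C\}\supset U_C.$$
By (5.1) and (5.2), we have $f_1>\rho$ and $\pm f_2\ge1-2\phi_{C_\pm}>1/2$ on $\Omega_{C_\pm}$. The two sets $\Omega_{C_\pm}$ are therefore disjoint subsets of $\Omega_C\setminus U_C$. It follows that all the sets $U_C$ are pairwise disjoint.

The next lemma bends the walls so that they are almost orthogonal to all faces and to each other. For a map $\Theta$, we write $|\xi|_*:=|D\Theta\,\xi|$ and denote the gradient in this metric, within a simplex, by $\nabla^*$. The symbol $P_0$ denotes moderate numbers independent of $\delta$.

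**Lemma 8.** *For small $\delta$, there is a tame homeomorphism $\Theta=\Theta_C$ of $Q$, with tame inverse, that preserves each simplex and is the identity outside $U_C$. It satisfies $\|D\Theta^{\pm1}\|\le P_0$. There are also tangent fields $n_1,n_2$ and a small $\rho_1$ such that, on $U_i(\rho_1)$,*
$$\partial_{n_j}f_i=\delta_{ij},\qquad\big|\nabla^*f_i-n_i/|n_i|_*^2\big|_*\le P_0\delta,\qquad 1/P_0\le|n_i|_*\le P_0. \tag{5.3}$$

**Proof.** Put
$$u_2:=\tfrac12\chi_{2,2\rho}(x_{C_+}-x_{C_-}),\qquad u:=-\chi_{1,2\rho}\,v_C/\phi_C,\qquad u_1:=u-(\partial_uf_2)u_2,$$
with $u:=0$ if $C=V$. These are tangent fields, and $\partial_{u_j}f_i=\delta_{ij}$ on $U_i(\rho)$. Apply Lemma 7 to each $f_i$ to obtain $(F_i,w_i)$. Then $1/P_0\le|w_i|\le P_0$ on $U_i(\rho)$.

On $U_1(\rho)$, let $a:=w_1\cdot w_2/|w_1|^2$. Take a small $\delta'$ and a spline $\theta$ supported in $[-\delta',\delta']$, with $\theta(0)=0$, $\theta'(0)=1$ and $|\theta'|\le c$. Replace $(F_2,w_2)$ by
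$$\big(F_2-a\theta(F_1),\ w_2-a\theta'(F_1)w_1\big).$$
Now $w_1\perp w_2$ where $F_1=0$. The term $\theta(F_1)\nabla a$ is at most $\delta$, and $\partial_{u_2}F_1=O(\delta)$. Hence the gradients remain $O(P_0)$, and the errors in Lemma 7 remain $O(P_0\delta)$. The only exception is $\partial_{u_1}(F_2-f_2)=O(P_0)$.

Set $e_i:=\chi_{i,\rho}(F_i-f_i)$ and $\Xi:=\mathrm{id}+e_1u_1+e_2u_2$. By Lemma 6(i), $\Xi$ maps each simplex into itself. On each simplex,
$$D\Xi=\mathrm{Id}+\sum_iu_i\otimes\nabla e_i+O(P_0\delta),$$
$$\det D\Xi=\det(\delta_{ij}+\partial_{u_j}e_i)+O(P_0\delta)=1+O(P_0\delta).$$
By Lemma 1(i), $\Theta:=\Xi^{-1}$ exists and has the stated properties.

Since $f_i$ is affine on simplices, $f_i\circ\Xi=F_i$ on $U_i(\rho/2)$. Thus the push-forward $\hat w_i$ of $w_i$ under $\Xi$ is within $P_0\delta$ of $\nabla^*f_i$ on $U_i(\rho/4)$. Let $\bar w_i:=\chi_{i,\rho/4}\,\hat w_i/\partial_{\hat w_i}f_i$.

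By the orthogonality of $w_1$ and $w_2$, both $\partial_{\bar w_1}f_2$ and $\partial_{\bar w_2}f_1$ are $O(P_0\delta)$ on $Y$. For small $\rho_1$, the same holds on $U_1(2\rho_1)\cap U_2(2\rho_1)$, because $x-f_1u_1-f_2u_2\in Y$ there. The fields
$$n_1:=\bar w_1-\chi_{2,2\rho_1}(\partial_{\bar w_1}f_2)u_2,\qquad n_2:=\bar w_2-\chi_{1,2\rho_1}(\partial_{\bar w_2}f_1)u_1$$
then satisfy (5.3). ∎

Fix $\delta$ small relative to $\varepsilon$ and $P_0$. From now on, $\Theta$ equals $\Theta_C$ on each $U_C$ and is the identity elsewhere.

Let $\psi$ be an even convex spline with $\psi(t)=|t|$ for $|t|\ge1$ and $|\psi'|<1$ on $(-1,1)$. Then $\mu(a,b):=(a+b-\psi(a-b))/2$ is a smoothed minimum. For a small $\eta$, chosen after $\rho_1$, define the *junction*
$$J_C:=\{f_1\ge0,\ \mu(f_1/\eta,|f_2|/\eta)\le1\}.$$
It is a thin neighbourhood of the two walls inside $\{f_1\ge0\}$, with rounded inner corners.

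### 5.3 Sections and Layers

Fix $C\ne V$ and a scale $r\in[s_C,s_{C'}]$, and write $v=v_C$.

**Definition 3.** A *section* at scale $r$ is a hypersurface $\Sigma$ in $\{1/3\le\lambda_C<1,\ 1/P\le\phi_C/r\le P\}$ that meets each ray of $C$ once. We require that, on a $1/P$-neighbourhood, $\Sigma$ is the zero set of a tame function $G$, and that some tangent field $w$ satisfies
$$\partial_vG\ge1/P,\qquad|v|_*\,|\nabla^*G-w|_*\le\varepsilon\,\partial_vG. \tag{5.4}$$

The second inequality is preserved under nonnegative combinations of the pairs $(\nabla^*G,w)$. We start with three kinds of sections.

**(S1)** If $\#C>1$, the outer boundary $\{f_1=0\}$ of $J_C$ is a section at scale $s_C$. Take $G=-f_1$ and use (5.3).

**(S2)** Let $C$ be the child of $C'$ with sign $\pm$, and let $f_1,f_2$ belong to $C'$. The zero set of $G=1-\mu(f_1/\eta,\pm f_2/\eta)$ is an inner boundary of $J_{C'}$ and a section at scale $s_{C'}$. Indeed,
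$$\partial_vf_1=-\phi_{C'}\le0,\qquad\partial_v(\pm f_2)=\pm f_2-1\le0,$$
and $G$ changes sign along each ray. Near the zero set, $\nabla^*G$ is a nonnegative combination of $-\nabla^*f_1$ and $\mp\nabla^*f_2$, with coefficient sum $1/\eta$. The $i$th coefficient vanishes outside $U_i(\rho_1)$, and on that set the corresponding derivative above is at most $-1/10$. Thus (5.3) gives (5.4). On the zero set, $\lambda_C\ge7/16$ and $\phi_C\ge s_{C'}/10$.

**(S3)** For a sufficiently large moderate $L$, the spheres $\{|x|=r\}$ with $Ls_C\le r\le s_{C'}/L$ are sections. By (5.2), $\Theta$ is the identity near them. Take $G=|x|-r$ and $w=v/|x|$, and use $|x_C|\le r/L$.

Between (S1) and (S2), only $\Theta_C$ and $\Theta_{C'}$ act. The first acts only where $\phi_C\le s_C$, and the second only where $\phi_C\ge s_{C'}/10$. Between sections at scale $r$ in this region, $\Theta$ therefore agrees with a homeomorphism that is tame at scale $r$.

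We parametrize a section by sliding $K_r$ along the rays and then applying $\Theta$. This is a tame immersion $\Psi$. A *mesh of the section* means a $\Psi$-mesh of the part of $K_r$ in the $m$-skeleton of $\mathbb T$. This part has dimension at most $m-1$, so Lemma 5 applies. The *forward normal* is the unit normal of $\Theta(\Sigma)$, within a simplex, on the side of $D\Theta\,v$.

**Definition 4.** A *layer* consists of two successive sections, a mesh of each, and an isomorphism $S_0\mapsto S_1$ between these meshes. The isomorphism preserves the order and membership in the simplices of $\mathbb T$. For each $S_0$ of top dimension in a cell, we require:

- **(L1)** Corresponding path edges of $S_0^{\Psi_0}$ and $S_1^{\Psi_1}$ make an angle $O(\varepsilon)$.
- **(L2)** Every vector from $\Psi_0(S_0)$ to $\Psi_1(S_1)$ makes an angle $O(\varepsilon)$ with the forward normals of both sets.

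No relation between the lengths of corresponding edges is required.

**Lemma 9.** *The region between two sections at scale $r$, at distance at least $r/P$ from each other, can be divided into moderately many layers. The meshes on the two given sections may be prescribed, provided that their mesh size is small.*

**Proof.** Take $r$ as the unit, and let $G_0,G_1$ define the sections in their order along the rays. Apply Lemma 7 to $\phi_C\circ\Theta^{-1}$ and the push-forward of $\lambda_Cv$, and pull back the result. This gives a function $\Phi\ge1/P$ satisfying (5.4) throughout the region.

For a small $\kappa$, let $\theta$ be a nondecreasing spline with $\theta(t)=t/\kappa$ for $t\le\kappa/2$ and $\theta(t)=1$ for $t\ge\kappa$. Extend $\theta(G_0)$ and $\theta(-G_1)$ by one outside the disjoint collars of the two sections. Set
$$F:=\frac{\theta(G_0)\Phi}{\theta(G_0)\Phi+\theta(-G_1)}.$$
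Then $F$ equals $0$ and $1$ on the given sections. Its gradient is a nonnegative combination of those of $G_0$, $G_1$ and $\Phi$. At each point, at least one coefficient is $\ge1/P$. Hence $F$ satisfies (5.4), and its level sets are sections.

Normalize the associated field $w$ so that $\partial_wF=1$. By (5.4), $D\Theta\,w$ makes an angle $O(\varepsilon)$ with the forward normal. Let $X$ be the tame inverse of $(\pi,F)$. For small $|\tau|$, put
$$\Lambda_\tau(x):=X\big(\pi(x+\tau w(x)),\,F(x)+\tau\big).$$
By Lemma 6(i), this map preserves the simplices of $\mathbb T$. Taylor expansion in $\tau$ gives
$$\Lambda_\tau(x)=x+\tau w(x)+O(P\tau^2),\qquad D\Lambda_\tau=\mathrm{Id}+O(P|\tau|). \tag{5.5}$$
Lemma 1(i), applied in $K_r$, shows that $\Lambda_\tau$ is a homeomorphism between level sets.

Cut the region along $F=j\tau$, where $\tau>0$ is small. In each piece, take a mesh on one side whose size is small relative to $\tau$, using the prescribed mesh if there is one. Transfer it to the other side by $\Lambda_{\pm\tau}$ and Lemma 4. The second formula in (5.5) gives (L1), and the first gives (L2). ∎

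The next lemma removes the dependence on the ratio $s_{C'}/s_C$. It is the reason for keeping track of constructibility.

**Lemma 10.** *Let $r_-:=Ls_C>0$ and $r_+:=s_{C'}/L\ge2r_-$. The region between the spheres of radii $r_-$ and $r_+$ can be divided into moderately many layers.*

**Proof.** For each real $r\in[r_-,r_+]$, regard $r$ as one more input coordinate. Lemma 5 gives a mesh of the sphere of radius $r$ with $\operatorname{diam}\Psi(S)\le\varepsilon r$, and all bounds are uniform in $r$. By (C1), one moderate list of partial functions $y_i(r)$ contains the vertices of these meshes for all $r$. Each function is defined by a formula of length $O(1)$.

Fix a constructible $\varepsilon$-net of moderate size on the unit sphere. Consider the following conditions on $r$, for all indices $i,j$, all tuples $S,S'$ of at most $m$ of the functions, all $\sigma\in\mathbb T$, and all net vectors $\omega$:

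- $y_i(r)$ is defined and lies in $K_r\cap\sigma$;
- $S$ spans a nondegenerate simplex in $K_r\cap\sigma$ satisfying (3.2) and $\operatorname{diam}\Psi(S)\le\varepsilon r$;
- $S$ and $S'$ intersect exactly in the face spanned by their common members;
- the direction of $\Psi(y_i)$ is within $\varepsilon$ of $\omega$;
- the direction of $\Psi(y_i)-\Psi(y_j)$ is within $\varepsilon$ of $\omega$.

Here $\Psi$ is evaluated in $\sigma$, where it is the intersection of an explicit ray with the sphere. Each condition thus has length $O(1)$. By (C3), moderately many constructible breakpoints, including $r_\pm$, divide $[r_-,r_+]$ into open intervals on which all the truth values are constant.

Take the mesh at one point of such an interval $(b,b')$, and move its vertices by the functions $y_i$. The simplices remain nondegenerate and nonoverlapping, and their interior facets remain paired. By Lemma 1(ii), they subdivide the same cells throughout $(b,b')$. Edge directions and radial directions change by $O(\varepsilon)$.

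If $b'\ge8b$, the resulting meshes at radii $2b$ and $b'/2$ form a single layer. Indeed, (L1) is immediate, and (L2) holds because the ratio of the radii is at least two.

Each remaining range of radii has ratio at least two, and its breakpoints divide it into ranges of ratio at most eight. Choosing among them greedily, we divide it into ranges of ratio between $2$ and $32$. Lemma 9 applies to each of these. ∎

### 5.4 Meshes of the Junctions

**Lemma 11.** *For each junction there is an abstract mesh of moderate size, with constructible vertex positions and almost orthogonal simplices, having the following property. In each $\sigma\in\mathbb T$ with $\dim\sigma\le m$, its simplices of top dimension are positively oriented. Modulo $\partial\sigma$, their boundary consists of the simplices $S^\Psi$ of meshes of the sections bounding $J_C$, oriented as $\partial\Theta(J_C)$. These section meshes can have any prescribed small size.*

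**Proof.** Let $Z_\pm:=\{f_1=0,\ \pm f_2\ge0\}$ and $Z_0:=\{f_1\ge0,\ f_2=0\}$. Their intersections with the simplices of $\mathbb T$ generate a complex $Z$ containing $Y$. By (5.3), they have codimension one in each simplex they meet, and $Y$ has codimension two. In $\mathbb R^2$, set
$$D:=\{0\le\xi_1\le2,\ |\xi_2|\le2,\ \mu(\xi_1,|\xi_2|)\le1\},$$
$$\Gamma_\pm:=[0,1]\times\{\pm2\},\qquad\Gamma_0:=\{2\}\times[-1,1].$$
Define
$$\mathcal N:=(Y\times D)\cup\bigcup_{j\in\{+,-,0\}}(Z_j\times\Gamma_j),\qquad E(z,\xi):=z+\eta\big(\xi_1n_1(z)+\xi_2n_2(z)\big).$$

By Lemmas 6(i) and 1(i), $E(\cdot,\xi)$ is a homeomorphism of each simplex. By (5.3), it adds exactly $\eta\xi_i$ to $f_i$ on $U_i(\rho_1)$. It therefore maps $Y$, $Z_\pm$ and $Z_0$ onto the sets obtained by replacing $f_i$ with $f_i-\eta\xi_i$ in their definitions. Hence $E$ maps $\mathcal N$ homeomorphically onto $J_C$. It remains an embedding if $D$ is enlarged within $[0,2]\times[-2,2]$.

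The two curved sides of $D$ are parametrized by $t=\xi_1-|\xi_2|\in[-1,1]$. Replace them by inscribed polygons with small equal steps in $t$. Draw the axis-parallel lines through their vertices, together with a fine uniform grid of lines in the ranges $0\le\xi_1\le1$ and $|\xi_2|\le1$, including $\xi_2=0$. Order the grid points by $\xi_1-|\xi_2|$, and split each rectangle along the diagonal from its first to its last corner. This triangulates the modified $D$, and all path edges of the triangles are parallel to the axes.

By Lemma 5, take a $\Theta$-mesh of small size of the part of $Z$ in the $m$-skeleton. The product triangulation then gives a semiregular mesh of the corresponding part of the modified $\mathcal N$. We have
$$DE(\dot z,\dot\xi)=(\mathrm{Id}+O(P\eta))\dot z+\eta(\dot\xi_1n_1+\dot\xi_2n_2).$$
In the metric $|\cdot|_*$, (5.3) shows that $n_1$ is normal to $Z_\pm$, that $n_2$ is normal to $Z_0$, and that $n_1\perp n_2$ on $Y$, all up to angles $O(\varepsilon)$. Thus $D(\Theta\circ E)$ sends the path edges of each simplex to almost orthogonal vectors. Place the vertices by $\Theta\circ E$. By (3.2), the simplices are almost orthogonal and positively oriented.

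Finally, parametrize the curved sides of $D$ by $t$. Each bounding section is then the image of a flat complex under a tame immersion, and the boundary of our mesh subdivides that complex. Projection along the rays and Lemma 4 turn this subdivision into a mesh of the section with the same vertex positions. ∎

## 6 Almost Nonobtuse Meshes

**Theorem 1.** *For each $d$ there is a constant $c(d)$ with the following property. Given $n\ge1$ simplices of any dimensions in $\mathbb R^d$ and $0<\gamma\le1/2$, there is a face-to-face triangulation of a box containing them such that:*

1. *each given simplex is a union of faces of the triangulation;*
2. *the number of simplices is at most $(n/\gamma)^{c(d)}$;*
3. *all dihedral angles of the simplices and of their faces are at most $\pi/2+\gamma$.*

*Moreover, the vertices can be ordered so that $\|\widetilde A^\top\widetilde A-\mathrm{Id}\|_2\le\gamma$ for every simplex.*

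**Proof.** It suffices to complete the induction for $(A_m)$, and then to take $m=d$ and $M=\lceil cn/\gamma\rceil$. The input of $(A_m)$ consists of subcomplexes of the $m$-skeleton of $\mathbb T$. We subdivide this skeleton.

*Step 1: Pieces.* Mesh each junction by Lemma 11. For each cluster $C\ne V$, proceed as follows.

- If $C=\{p\}$, apply Lemma 9 between the sphere of radius $s_{C'}/L$ and (S2). The part inside the sphere will be a cone from $p$.
- If $0<s_{C'}<2L^2s_C$, apply Lemma 9 between (S1) and (S2).
- Otherwise, apply Lemma 10. Apply Lemma 9 from (S1) to the first sphere and from the last sphere to (S2).

The separation required in Lemma 9 follows from (5.2) and the choice of $L$. In the second case, it follows from the inequalities on $\Omega_{C_\pm}$ in Section 5.2 and $\eta\ll\rho$. On (S1) and (S2), we prescribe the meshes from Lemma 11, whose size is chosen after the parameters of Lemma 9.

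*Step 2: Joins.* Every other section carries at most two meshes, one from each adjacent layer. Choose a common refinement of small size by Lemma 5. On the boundaries of the junctions, keep the prescribed meshes. Cone the refined mesh of the innermost sphere about each $p\in V$ from $p$. The resulting simplices are almost orthogonal.

Regard a layer as an abstract prism, triangulated by (2.1) using its original meshes. Each simplex is a join $\alpha*\beta$, with
$$\alpha=[a_0,\dots,a_i],\qquad\beta=[b_i,\dots,b_k].$$
Replace it by all joins $\alpha'*\beta'$, where $\alpha'\subset\alpha$ and $\beta'\subset\beta$ are simplices of the two refinements, of the same dimensions as $\alpha$ and $\beta$. This is again a triangulation of the prism. Place its vertices by $\Psi_0$ and $\Psi_1$.

Both $\alpha'^{\,\Psi_0}$ and $\beta'^{\,\Psi_1}$ are almost orthogonal. By (3.2), their direction spaces are within $O(\varepsilon)$ of those of $\alpha^{\Psi_0}$ and $\beta^{\Psi_1}$. By (L1), these two spaces are orthogonal up to $O(\varepsilon)$. By (L2), every edge between the two simplices is orthogonal to both, up to $O(\varepsilon)$. The join is therefore almost orthogonal, whichever factor is listed first. The same comparison shows that it has the orientation of the prism, with the vertical direction replaced by the forward normal.

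Order all vertices in blocks, with one block for each junction, each other section, and each point of $V$. Within each block, keep the existing order. Every simplex is then almost orthogonal.

*Step 3: Conformity.* Fix $\sigma\in\mathbb T$ with $1\le\dim\sigma\le m$. All the maps used preserve $\sigma$, so the simplices constructed for $\sigma$ lie in it. They are positively oriented. The two pieces adjacent to a section induce the same simplices on it, with opposite orientations. Hence the boundary of the sum of all these simplices lies in $\partial\sigma$.

A vertex $p$ of $\sigma$ is an extreme point, so it belongs only to the cone simplices at $p$. The rays of $\{p\}$ start at $p$, and these cones cover almost every nearby point once. By Lemma 1(ii), we have triangulated $\sigma$.

The simplices constructed for a face of $\sigma$ are faces of those constructed for $\sigma$. The triangulations thus form a mesh of the $m$-skeleton. There are $2N-1$ clusters, and each contributes moderately many simplices with constructible vertices. This proves $(A_m)$. ∎

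**Example 1.** Let $\Omega\subset\mathbb R^d$ be a bounded domain whose boundary and interfaces are a union of $n$ simplices. The simplices of Theorem 1 contained in $\overline\Omega$ form a conforming mesh of it. On this mesh and all its edgewise subdivisions, $H_T/h_T=d!\,(1+O(\gamma))$. Lemma 2 then gives
$$|u-I_Tu|_{W^{1,\infty}(T)}\le c\,h_T\,|u|_{W^{2,\infty}(T)}$$
with a constant independent of $\Omega$.

**Remark 1.** The angle $\pi/2$ is optimal. If the dihedral angles must be at most $\pi/2-\gamma$, no size bound depending only on $n$ exists, even for point sets [3].

**Remark 2.** The exponent $c(d)$ produced by the proof is very large, and we have not estimated it. The proof also does not cover $\gamma=0$. It leaves open whether exactly nonobtuse conforming meshes of polynomial size exist for $d\ge3$.
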